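# A product Feynman–Kac formula for the planar delta-Bose gas from every initial configuration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Y.-T. Chen represented the semigroup of the two-dimensional $N$-body delta-Bose gas by a diffusion with a possibly finite lifetime. His formula requires distinct starting points and involves singular local-time integrals. We prove that this lifetime is infinite. We then prove a Feynman–Kac formula of product form. It has no lifetime and no local times, and after normalisation it holds from every configuration, including $N$ coincident particles. It yields two-sided heat kernel bounds and the exact singularity of the kernel at every multiple collision. As a consequence, the $N$-th moment of the critical 2d stochastic heat flow averaged over a ball of radius $\delta$ is asymptotic to $c_N(t)(\log\frac1\delta)^{\binom N2}$. This answers a question of Liu and Zygouras.

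## 1. Introduction

### 1.1 The model and previous results

Fix $N\ge2$. For $z=(z^1,\dots,z^N)\in\mathbb R^{2N}$ and a pair $\sigma=\{i<j\}$, put $z_\sigma=z^j-z^i$. Let $D$ be the set where no $z_\sigma$ vanishes, and $S$ the set where at least two vanish.

For each pair fix $\lambda_\sigma\in\mathbb R$ and a probability density $\phi_\sigma\in C_c(\mathbb R^2)$. With $L=\log(1/\varepsilon)$ and Euler's constant $\gamma$, set
$$v_{\sigma,\varepsilon}(x)=\Big(\frac{2\pi}{L}+\frac{2\pi\lambda_\sigma}{L^2}\Big)\frac{\phi_\sigma(x/\varepsilon)}{\varepsilon^{2}},$$
$$\tfrac12\log\beta_\sigma=\log2+\lambda_\sigma-\gamma-\iint\phi_\sigma(x)\phi_\sigma(y)\log|x-y|\,dx\,dy.\tag{1.1}$$
Let $Z$ be the coordinate process and $\mathbb W_z$ Wiener measure started at $z$. Define
$$I^\varepsilon_t=\sum_\sigma\int_0^tv_{\sigma,\varepsilon}((Z_s)_\sigma)\,ds,\qquad Q^\varepsilon_tf(z)=\mathbb W_z\big[e^{I_t^\varepsilon}f(Z_t)\big].$$
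The delta-Bose semigroup is $Q_tf(z)=Q^0_tf(z)=\lim_{\varepsilon\to0}Q_t^\varepsilon f(z)$ for $z\in D$.

This limit equals a series of collision diagrams. See [C1] for equal couplings, [C4, (1.3)] in general, and [DFT, GQT, GH] for the $L^2$ theory. We do not use the series, and our argument proves again that the limit exists.

Put $\kappa_\sigma(x)=K_0(\sqrt{\beta_\sigma}|x|)$, where $K_\nu$ is the Macdonald function. For $N=2$, probabilistic representations are given in [C2, CM]. For $N\geq3$, the best result I know is Chen's [C4, Theorem 1.1]. Given weights $w_\sigma>0$, let $\Phi(z)=\sum_\sigma w_\sigma\kappa_\sigma(z_\sigma)$. For $z\in D$ and bounded Borel $f\ge0$, he proves
$$Q_tf(z)=\Phi(z)\,\mathbb E^{\beta,w}_z\Big[\frac{e^{A_t}f(Z_t)}{\Phi(Z_t)};\ t<T_\partial\Big].\tag{1.2}$$
The functional $A_t$ contains integrals of $\kappa_{\sigma'}((Z_s)_{\sigma'})$ against the contact local times of the pairs $\sigma\ne\sigma'$.

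The process in (1.2) is the *many-$\delta$ motion* of [C3, Theorem 3.1]. We use only the following properties of it.

- It starts from any $z\notin S$ and solves $dZ=\nabla\log\Phi(Z)\,dt+dW$ on $[0,T_\partial)$.
- Its lifetime is $T_\partial=\lim_mT^m$, where the $T^m$ are the successive contact-creation times.
- At each finite $T^m$ exactly one pair $\sigma_m$ is in contact, and $\sigma_{m+1}\ne\sigma_m$.

Chen also proposed a formula based on a *product* of two-body functions [C2, Remark 2.3]. In [C3, §2] he leaves open both the construction of the corresponding process and the proof of the formula.

The best estimate I know near multiple collisions is due to Liu and Zygouras [LZ]. They show that the $N$-th moment of the stochastic heat flow averaged over a $\delta$-ball lies between $c(\log\frac1\delta)^{\binom N2}$ and $(\log\frac1\delta)^{\binom N2+o(1)}$. They ask whether the $o(1)$ can be removed. The recent results [LW, FS] concern a different regime, $N\to\infty$.

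### 1.2 New results

**Theorem 1.** *For all $N$, $\beta$, $w$ and all $z\notin S$, we have $\mathbb P_z^{\beta,w}(T_\partial=\infty)=1$. Hence (1.2) holds without the restriction $t<T_\partial$.*

For the main theorem, define
$$\Pi(z)=\prod_\sigma\kappa_\sigma(z_\sigma),\qquad \Pi_\varepsilon(z)=\prod_\sigma K_0\big(\sqrt{\beta_\sigma}(|z_\sigma|+\varepsilon)\big),\qquad b_\sigma=\nabla\log\kappa_\sigma .$$
On $D$, define the three-body potential
$$U(z)=\frac{\Delta\Pi(z)}{2\Pi(z)}=\sum_\sigma\beta_\sigma+\sum_{i}\ \sum_{\substack{j<k\\ j,k\ne i}}b_{ij}(z^i-z^j)\cdot b_{ik}(z^i-z^k).$$
Consider the equation $dZ=\nabla\log\Pi(Z)\,dt+dW$, that is,
$$dZ^i_t=\sum_{j\ne i}b_{ij}(Z^i_t-Z^j_t)\,dt+dW^i_t,\qquad1\le i\le N.\tag{1.3}$$
Throughout, a solution of an SDE must have an absolutely convergent drift integral on compact time intervals. By the occupation formula, solutions spend zero Lebesgue time outside $D$. We set singular drifts, $U$ and $1/\Pi$ equal to zero there.

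**Theorem 2 (product formula).**

(a) *For every $z\in\mathbb R^{2N}$, equation (1.3) has a global weak solution, unique in law. The laws $\mathbf P_z$ form a strong Feller diffusion, and $\mathbf P_z(Z_t\notin S\ \text{for all }t>0)=1$.*

(b) *For all $q,t<\infty$, we have $\sup_z\mathbf E_z\exp\big(q\int_0^t|U(Z_s)|ds\big)<\infty$.*

(c) *Let $t>0$. Let $F$ be a bounded continuous functional on $C([0,t];\mathbb R^{2N})$, or let $F=f(Z_t)$ with $f$ bounded Borel. Then, locally uniformly in $z\in\mathbb R^{2N}$,*
$$\lim_{\varepsilon\to0}\frac{\mathbb W_z[e^{I^\varepsilon_t}F]}{\Pi_\varepsilon(z)}=\mathbf E_z\Big[e^{\int_0^tU(Z_s)ds}\frac{F}{\Pi(Z_t)}\Big].\tag{1.4}$$
*The right side is finite and continuous on all of $\mathbb R^{2N}$. In particular,*
$$Q_tf(z)=\Pi(z)\,\mathbf E_z\Big[e^{\int_0^tU(Z_s)ds}\frac{f(Z_t)}{\Pi(Z_t)}\Big],\qquad z\in D.\tag{1.5}$$

Put
$$\ell(r)=1+\log^+(1/r),\qquad J^\varepsilon_t(z)=\prod_\sigma\frac{\ell(|z_\sigma|+\varepsilon)}{\ell(|z_\sigma|+\varepsilon+\sqrt t)}.$$

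**Theorem 3 (kernel bounds).** *There is $\varepsilon_0>0$ such that, for each $T<\infty$, there are $c,C>0$ with the following property. For $0\le\varepsilon\le\varepsilon_0$ and $0<t\le T$, the operator $Q_t^\varepsilon$ has a kernel satisfying*
$$c\,t^{-N}e^{-C|x-y|^2/t}\le\frac{Q^\varepsilon_t(x,y)}{J^\varepsilon_t(x)J^\varepsilon_t(y)}\le C\,t^{-N}e^{-c|x-y|^2/t},$$
*and $cJ_t^\varepsilon\le Q^\varepsilon_t1\le CJ_t^\varepsilon$. When $\varepsilon=0$, the points are taken in $D$. Moreover, $Q_t(x,y)/(\Pi(x)\Pi(y))$ extends to a continuous, strictly positive function on $(0,\infty)\times\mathbb R^{2N}\times\mathbb R^{2N}$.*

Since $\Pi/\Phi\to\infty$ at each point of $S$, the expectation in (1.2) with $f=1$ diverges there. So the normalisation by $\Phi$ cannot be extended to $S$, and $\Pi$ is the correct normalisation up to locally bounded factors.

Now take $\lambda_\sigma=\lambda$ and $\phi_\sigma=\phi$, where $\phi$ is a covariance function. Let $u_\varepsilon$ solve
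$$\partial_tu=\tfrac12\Delta u+(2\pi/L+2\pi\lambda/L^2)^{1/2}\,u\,\xi_\varepsilon,\qquad u(0,\cdot)=1,$$
where $\xi_\varepsilon$ is white in time with spatial covariance $\varepsilon^{-2}\phi(\cdot/\varepsilon)$. Let $\mathscr Z_t$ be the critical stochastic heat flow [CSZ] with flat initial data, in the matching normalisation. The standard moment formulas [GQT, CSZ, LZ] are
$$\mathbb E\prod_iu_\varepsilon(t,z^i)=Q^\varepsilon_t1(z),\qquad\mathbb E[\mathscr Z_t(\varphi)^N]=\int\varphi^{\otimes N}\,Q_t1\,dz.\tag{1.6}$$

**Corollary 4.** *Let $t>0$ and $c_N(t)=\mathbf E_0[e^{\int_0^tU(Z_s)ds}/\Pi(Z_t)]$, with all particles starting at the origin. Then $0<c_N(t)<\infty$. Let $\varphi$ be a bounded, compactly supported probability density, and put $\varphi_\delta=\delta^{-2}\varphi(\cdot/\delta)$. Then*
$$\lim_{\delta\to0}\frac{\mathbb E[\mathscr Z_t(\varphi_\delta)^N]}{(\log\frac1\delta)^{\binom N2}}=\lim_{\varepsilon\to0}\frac{\mathbb E[u_\varepsilon(t,0)^N]}{(\log\frac1\varepsilon)^{\binom N2}}=c_N(t).$$

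**Method.** We conjugate the regularised Hamiltonian by a product of approximate two-body ground states. The square of this product is a Muckenhoupt weight, uniformly in $\varepsilon$. The remaining potential has size $r^{-2}\log^{-2}(1/r)$ when three particles are at mutual distances of order $r$. The logarithms put it in the Kato class.

Product trial functions go back to Jastrow [J], and the use of weighted energy forms for point interactions goes back to [AHS]. Muckenhoupt weights were used for interacting Bessel particles in [AvR].

Constants below may depend on $N$, on the data $(\lambda_\sigma,\phi_\sigma)$, and on fixed parameters $q,T$. They do not depend on $\varepsilon\in[0,\varepsilon_0]$ or on space variables. We take $\varepsilon_0$ small, and set $1/L=0$ when $\varepsilon=0$.

## 2. The trial function

Put $g(r)=1/(r\ell(r))$. Both $\ell$ and $g$ are nonincreasing, and for $r,R>0$,
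$$\ell(r)\le\ell(R)\,\ell(r/R),\qquad g(r)\le g(R)\max(1,R/r).\tag{2.1}$$
Fix a smooth radial function $\theta:\mathbb R^2\to[0,1]$ that equals $0$ on $|x|\le1$ and $1$ on $|x|\ge2$.

Consider one pair and drop the index $\sigma$. Choose $R_0\geq1$ with $\operatorname{supp}\phi\subset\{|x|\le R_0\}$. We have $\Delta\kappa=\beta\kappa-2\pi\delta_0$ and $|\nabla\kappa(x)|\le C/|x|$. Near the origin,
$$\kappa(x)=-\log|x|+c_0+O(|x|),\qquad c_0=\log2-\gamma-\tfrac12\log\beta.$$
Define
$$\omega(y)=\lambda+c_0-\int\phi(y')\log|y-y'|\,dy',\qquad \rho_\varepsilon(x)=\frac{\phi(x/\varepsilon)}{\varepsilon^2}\Big(1+\frac{\omega(x/\varepsilon)}L\Big).$$
Relation (1.1) says exactly that $\int\omega\phi=0$. Hence $\rho_\varepsilon$ is a probability density for small $\varepsilon$. Set
$$\psi_\varepsilon=\rho_\varepsilon*\kappa+\theta,\qquad\psi_0=\kappa+\theta.$$
For $\varepsilon>0$, the function $\psi_\varepsilon$ is $C^1$ and has a bounded continuous distributional Laplacian.

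**Lemma 2.1.** *Uniformly in $x$ (with $x\neq0$ if $\varepsilon=0$),*
$$\psi_\varepsilon(x)=(1+O(1/L))\big[K_0(\sqrt\beta(|x|+\varepsilon))+\theta(x)\big]\asymp\ell(|x|+\varepsilon),\tag{2.2}$$
*and $|\nabla\log\psi_\varepsilon(x)|\le Cg(|x|+\varepsilon)$. For each $\delta>0$, we have $\psi_\varepsilon\to\psi_0$ and $\nabla\psi_\varepsilon\to\nabla\psi_0$ uniformly on $|x|\ge\delta$. Finally, with $v_0=\eta_0=0$,*
$$\frac{\Delta\psi_\varepsilon}{\psi_\varepsilon}+v_\varepsilon=\beta+\frac{\Delta\theta-\beta\theta}{\psi_\varepsilon}+\eta_\varepsilon,\qquad|\eta_\varepsilon(x)|\le\frac{C}{\varepsilon^2L^3}\mathbf 1_{\{|x|\le R_0\varepsilon\}}.\tag{2.3}$$

*Proof.* The case $\varepsilon=0$ is immediate, so let $\varepsilon>0$. For $x=\varepsilon y$ with $|y|\le2R_0$, the estimates on $\kappa$ give
$$\psi_\varepsilon(x)=L+\omega(y)-\lambda+O(1/L),\qquad|\nabla\psi_\varepsilon(x)|\le C/\varepsilon.\tag{2.4}$$
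For $|x|\ge2R_0\varepsilon$, use $|\nabla\kappa|\le C/|x|$ and the mean value theorem. In both regions we obtain $|\nabla\psi_\varepsilon(x)|\le C/(|x|+\varepsilon)$ and
$$\psi_\varepsilon(x)=K_0(\sqrt\beta(|x|+\varepsilon))+\theta(x)+O\big(\varepsilon/(|x|+\varepsilon)\big).$$
The main term is comparable to $\ell(|x|+\varepsilon)$. The relative error is therefore at most $C\varepsilon g(|x|+\varepsilon)\le C\varepsilon g(\varepsilon)\le C/L$. This proves (2.2) and the gradient bound. The convergence follows from uniform continuity of $\kappa$ and $\nabla\kappa$ on $|x|\ge\delta/2$.

Since $\Delta\psi_\varepsilon=\beta(\psi_\varepsilon-\theta)+\Delta\theta-2\pi\rho_\varepsilon$, the identity in (2.3) holds with
$$\eta_\varepsilon(\varepsilon y)=\frac{2\pi\phi(y)}{\varepsilon^2\psi_\varepsilon(\varepsilon y)}\Big[\Big(\frac1L+\frac\lambda{L^2}\Big)\psi_\varepsilon(\varepsilon y)-1-\frac{\omega(y)}L\Big].$$
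By (2.4), on the support of $\phi$ the bracket is $O(L^{-2})$ and $\psi_\varepsilon(\varepsilon y)\asymp L$. ∎

Now set
$$\Psi_\varepsilon(z)=\prod_\sigma\psi_{\sigma,\varepsilon}(z_\sigma),\qquad\mu_\varepsilon(dz)=\Psi_\varepsilon(z)^2dz,\qquad V_\varepsilon(z)=\frac{\Delta\Psi_\varepsilon(z)}{2\Psi_\varepsilon(z)}+\sum_\sigma v_{\sigma,\varepsilon}(z_\sigma).$$
For $\varepsilon=0$, derivatives are taken pointwise on $D$. We have $c\le\Psi_\varepsilon\le C\Psi_0$, and $\Psi_\varepsilon\to\Psi_0$ on $D$. The product rule gives
$$V_\varepsilon=\sum_\sigma\Big(\frac{\Delta\psi_{\sigma,\varepsilon}}{\psi_{\sigma,\varepsilon}}+v_{\sigma,\varepsilon}\Big)(z_\sigma)+\frac12\sum_{\sigma\ne\sigma'}\nabla_z\log\psi_{\sigma,\varepsilon}(z_\sigma)\cdot\nabla_z\log\psi_{\sigma',\varepsilon}(z_{\sigma'}).$$
Define
$$G(z)=1+\sum_\sigma g(|z_\sigma|)+\sum_{\sigma\ne\sigma'}g(|z_\sigma|)g(|z_{\sigma'}|),\qquad \mathcal R_\varepsilon(z)=\sum_\sigma|\eta_{\sigma,\varepsilon}(z_\sigma)|.$$
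Lemma 2.1 and the bound $|b_\sigma(x)|\le C(1+g(|x|))$ give
$$|V_\varepsilon|\le CG+\mathcal R_\varepsilon,\qquad|\nabla\log\Psi_\varepsilon|+|U|\le CG.\tag{2.5}$$

## 3. Uniform Gaussian and Kato bounds

Let $\mathcal N_\delta=\{z:\min_\sigma|z_\sigma|\le2\delta\}$ for $0<\delta\le\infty$.

**Lemma 3.1.** *For every ball $B=B(z,R)$,*
$$\mu_\varepsilon(B)\asymp|B|\prod_\sigma\ell(|z_\sigma|+\varepsilon+R)^2\le C|B|\inf_B\Psi_\varepsilon^2,\tag{3.1}$$
$$\frac1{\mu_\varepsilon(B)}\int_{B\cap \mathcal N_\delta}G\,d\mu_\varepsilon\le C(1+g(R)^2)\min(1,\delta/R)^{1/4},\tag{3.2}$$
$$\frac1{\mu_\varepsilon(B)}\int_B\mathcal R_\varepsilon\,d\mu_\varepsilon\le\frac CL\,g(R)^2.\tag{3.3}$$

*Proof.* For $y\in B$ we have $|y_\sigma-z_\sigma|\le2R$, so
$$\frac14\min\Big(1,\frac{|y_\sigma|}R\Big)\le\frac{|y_\sigma|+\varepsilon}{|z_\sigma|+\varepsilon+R}\le2.$$
By (2.1) and (2.2),
$$c\le\frac{\psi_{\sigma,\varepsilon}(y_\sigma)}{\ell(|z_\sigma|+\varepsilon+R)}\le C\,\ell(|y_\sigma|/R).\tag{3.4}$$

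Let $\langle\cdot\rangle$ denote the average over $y$ uniform in $B$. For $\sigma\ne\sigma'$, the linear map $y\mapsto(y_\sigma,y_{\sigma'})$ is onto $\mathbb R^4$. Hence $y_\sigma/R$ and $(y_\sigma,y_{\sigma'})/R$ have densities bounded by a constant independent of $B$. In particular, every moment of $\ell(|y_\sigma|/R)$ is bounded. With (3.4) and Hölder's inequality, this gives (3.1), and also
$$\mu_\varepsilon(B)^{-1}\int_Bh\,d\mu_\varepsilon\le C\langle h^{5/4}\rangle^{4/5}\qquad(h\ge0).$$

The function $|x|^{-3/2}$ is locally integrable in $\mathbb R^2$. So (2.1) and the density bounds give
$$\langle G^{3/2}\rangle^{2/3}\le C(1+g(R)^2),\qquad\langle\mathbf 1_{\mathcal N_\delta}\rangle\le C\min(1,\delta/R)^2.$$
Since $\langle G^{5/4}\mathbf 1_{\mathcal N_\delta}\rangle^{4/5}\le\langle G^{3/2}\rangle^{2/3}\langle\mathbf 1_{\mathcal N_\delta}\rangle^{2/15}$, we obtain (3.2).

For (3.3), let $\varepsilon>0$, fix $\sigma$, and suppose that $B'=B\cap\{|y_\sigma|\le R_0\varepsilon\}$ is nonempty. Then $\ell(|z_\sigma|+\varepsilon+R)\ge c\,\ell(\varepsilon+R)$, and $\psi_{\sigma,\varepsilon}(y_\sigma)\le CL$ on $B'$. With $p=N(N-1)$, the density bounds give
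$$\Big\langle\mathbf 1_{B'}\prod_{\sigma'\ne\sigma}\ell(|y_{\sigma'}|/R)^2\Big\rangle\le\Big\langle\mathbf 1_{B'}\Big(1+\sum_{\sigma'\ne\sigma}\ell(|y_{\sigma'}|/R)^p\Big)\Big\rangle\le\frac{C\varepsilon^2}{(\varepsilon+R)^2}.$$
Using (2.3), (3.1), and (3.4) for $\sigma'\ne\sigma$, the contribution of $\sigma$ to (3.3) is at most
$$\frac C{\varepsilon^2L^3}\cdot\frac{L^2}{\ell(\varepsilon+R)^2}\cdot\frac{\varepsilon^2}{(\varepsilon+R)^2}=\frac CL\,g(\varepsilon+R)^2\le\frac CL\,g(R)^2.\qquad∎$$

We use the following known theorem.

**Fact** [FKS, K, St]. *Let $w$ be a weight on $\mathbb R^d$ with $\int_Bw\int_Bw^{-1}\le A|B|^2$ for all balls $B$, and let $\mu=w\,dz$. The form $\frac12\int|\nabla u|^2d\mu$ on $\{u\in W^{1,1}_{\rm loc}:u,\nabla u\in L^2(\mu)\}$ is a conservative Dirichlet form with core $C_c^\infty$. The measure $\mu$ is doubling. The form has a continuous symmetric heat kernel with respect to $\mu$, and*
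$$\frac{c\,e^{-C|x-y|^2/t}}{\mu(B(x,\sqrt t))}\le p_t(x,y)\le\frac{C\,e^{-c|x-y|^2/t}}{\mu(B(x,\sqrt t))}.\tag{3.5}$$
*Bounded solutions of its heat equation satisfy interior Hölder estimates. All constants depend only on $d$ and $A$.*

Here [FKS] gives doubling and the Poincaré inequality, [K] identifies the domain, and [St] gives the parabolic consequences.

By (3.1), the Fact applies to $\mu_\varepsilon$ uniformly in $\varepsilon\in[0,\varepsilon_0]$. Write $p^\varepsilon_t$ for the kernel and $P^\varepsilon_t$ for the semigroup. By (3.5), they define a Feller diffusion from every point, with laws $P^\varepsilon_z$ and expectations $E_z^\varepsilon$, and
$$E_z^\varepsilon|Z_t-Z_s|^4\le C|t-s|^2.\tag{3.6}$$
Define
$$\|h\|_{\varepsilon,t}=\sup_zE^\varepsilon_z\int_0^t|h(Z_s)|\,ds,\qquad\Theta_\delta(z)=\prod_\sigma\theta(z_\sigma/\delta).$$
The functions $\Theta_\delta V_0$ and $\Theta_\delta\nabla\log\Psi_0$ are bounded and continuous.

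**Lemma 3.2.** *For all $q,T<\infty$,*
$$\sup_{\varepsilon,z}E^\varepsilon_z\exp\Big(q\int_0^T(G+|V_\varepsilon|)(Z_s)\,ds\Big)<\infty,\tag{3.7}$$
$$\lim_{\delta\to0}\limsup_{\varepsilon\to0}\Big(\|V_\varepsilon-\Theta_\delta V_0\|_{\varepsilon,T}+\|\nabla\log\Psi_\varepsilon-\Theta_\delta\nabla\log\Psi_0\|_{\varepsilon,T}\Big)=0.\tag{3.8}$$
*The limit (3.8) also holds with $\varepsilon$ fixed at $0$.*

*Proof.* Sum (3.5) over dyadic annuli and use doubling. This gives
$$P_s^\varepsilon|h|(z)\le C\sup_{R\ge\sqrt s}\frac1{\mu_\varepsilon(B(z,R))}\int_{B(z,R)}|h|\,d\mu_\varepsilon.$$
For $t\le1$ we have
$$\int_0^tg(\sqrt s)^2\,ds=\frac2{\ell(\sqrt t)}.$$
So (2.5) and Lemma 3.1 give $\|G+|V_\varepsilon|\|_{\varepsilon,t}\le C/\ell(\sqrt t)$, which tends to zero with $t$ uniformly in $\varepsilon$. Khasminskii's lemma and the Markov property give (3.7).

Next,
$$|V_\varepsilon-\Theta_\delta V_0|\le\Theta_\delta|V_\varepsilon-V_0|+\mathcal R_\varepsilon+CG\mathbf 1_{\mathcal N_\delta}.$$
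For fixed $\delta$, the first term tends to zero uniformly as $\varepsilon\to0$, by Lemma 2.1. The second has norm at most $C/L$. The third has norm at most
$$C\int_0^T(1+g(\sqrt s)^2)\min(1,\delta/\sqrt s)^{1/4}\,ds,$$
which tends to zero with $\delta$. The drift is treated in the same way. ∎

## 4. Removing the regularisation

Say that $h^\varepsilon\to h^0$ *continuously* if $h^{\varepsilon_n}(\xi_n)\to h^0(\xi)$ whenever $\varepsilon_n\to0$ and $\xi_n\to\xi$, with $\varepsilon_n=0$ allowed. Equivalently, $h^0$ is continuous and the convergence is locally uniform.

In the dominated convergence arguments below we use three bounds: $p_t^\varepsilon(x,y)\le Ct^{-N}e^{-c|x-y|^2/t}$, $\Psi_\varepsilon\le C\Psi_0$, and $\sup_z\mu_0(B(z,1))<\infty$.

**Lemma 4.1.** *We have $p^\varepsilon\to p^0$ continuously on $(0,\infty)\times\mathbb R^{2N}\times\mathbb R^{2N}$.*

*Proof.* By the Hölder estimates and symmetry, the kernels are locally bounded and equicontinuous. Let $\tilde p$ be a locally uniform limit along a sequence $\varepsilon\to0$.

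Fix $\alpha>0$ and $f\in C_c$. The resolvents $u_\varepsilon=\int_0^\infty e^{-\alpha t}P_t^\varepsilon f\,dt$ converge boundedly and pointwise to
$$u=\int_0^\infty e^{-\alpha t}\int\tilde p_t(\cdot,y)f(y)\,\mu_0(dy)\,dt.$$
For $\varphi$ in the form domain they satisfy
$$\int\big(\tfrac12\nabla u_\varepsilon\cdot\nabla\varphi+\alpha u_\varepsilon\varphi-f\varphi\big)\Psi_\varepsilon^2\,dz=0.\tag{4.1}$$
Taking $\varphi=u_\varepsilon$ shows that $\Psi_\varepsilon u_\varepsilon$ and $\Psi_\varepsilon\nabla u_\varepsilon$ are bounded in $L^2(dz)$. Since $1/\Psi_\varepsilon\to1/\Psi_0$ boundedly almost everywhere, their weak limits are $\Psi_0u$ and $\Psi_0\nabla u$. So $u$ lies in the form domain for $\mu_0$.

For $\varphi\in C_c^\infty$, the functions $\Psi_\varepsilon\varphi$ and $\Psi_\varepsilon\nabla\varphi$ converge strongly in $L^2(dz)$. Thus (4.1) passes to the limit, and $u=\int_0^\infty e^{-\alpha t}P_t^0f\,dt$. Continuity and uniqueness of Laplace transforms give $\tilde p=p^0$. ∎

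Since $p^\varepsilon$ is continuous, positive and symmetric, bridges of length $t$ exist between all points. The time reversal of the bridge from $x$ to $y$ is the bridge from $y$ to $x$ [FPY]. Write $E^{\varepsilon,t}_{x,y}$ for bridge expectation, and define
$$k^{\varepsilon,h}_t(x,y)=p^\varepsilon_t(x,y)\,E^{\varepsilon,t}_{x,y}\big[e^{\int_0^th(Z_s)ds}\big],\qquad k^\varepsilon=k^{\varepsilon,V_\varepsilon},$$
$$\Gamma=\big[\mu_\varepsilon(B(x,\sqrt t))\,\mu_\varepsilon(B(y,\sqrt t))\big]^{-1/2}\le Ct^{-N}.$$

**Proposition 4.2.** *For $0<t\le T$,*
$$c\,\Gamma e^{-C|x-y|^2/t}\le k_t^\varepsilon(x,y)\le C\,\Gamma e^{-c|x-y|^2/t}.\tag{4.2}$$
*Moreover, $k^\varepsilon\to k^0$ continuously on $(0,\infty)\times\mathbb R^{2N}\times\mathbb R^{2N}$.*

*Proof.* Abbreviate $p=p_t^\varepsilon(x,y)$ and $k=k_t^\varepsilon(x,y)$. If $X\ge0$ depends only on the path up to time $t/2$, then
$$p\,E^{\varepsilon,t}_{x,y}[X]=E_x^\varepsilon\big[X\,p^\varepsilon_{t/2}(Z_{t/2},y)\big]\le\frac{C\,E^\varepsilon_x[X]}{\mu_\varepsilon(B(y,\sqrt t))}.$$
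Time reversal gives the corresponding bound for the second half of the path. Split time integrals at $t/2$. Cauchy–Schwarz and (3.7) give
$$p\,E^{\varepsilon,t}_{x,y}\big[e^{q\int_0^t(G+|V_\varepsilon|)(Z_s)ds}\big]\le C\Gamma.\tag{4.3}$$
The Markov property gives $E_x^\varepsilon(\int_0^t|h(Z_s)|ds)^2\le2\|h\|_{\varepsilon,t}^2$, and so
$$p\,E^{\varepsilon,t}_{x,y}\Big[\Big(\int_0^t|h(Z_s)|ds\Big)^2\Big]\le Ct^{-N}\|h\|^2_{\varepsilon,t}.\tag{4.4}$$

By Cauchy–Schwarz and (4.3),
$$k^2\le p\cdot k^{\varepsilon,2V_\varepsilon}_t(x,y)\le Cp\Gamma,\qquad p^2\le k\cdot k_t^{\varepsilon,-V_\varepsilon}(x,y)\le Ck\Gamma.$$
By doubling, (3.5) also holds with prefactor $\Gamma$. This proves (4.2).

Now let $h$ be bounded and continuous. Expanding the exponential gives
$$k_t^{\varepsilon,h}(x,y)=\sum_{n\ge0}t^n\int_{0<s_1<\dots<s_n<1}\Big[\int\prod_{j=0}^np^\varepsilon_{t(s_{j+1}-s_j)}(y_j,y_{j+1})\prod_{j=1}^nh(y_j)\mu_\varepsilon(dy_j)\Big]ds,$$
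where $s_0=0$, $s_{n+1}=1$, $y_0=x$ and $y_{n+1}=y$. For fixed $s$, the bracket converges continuously, by Lemma 4.1 and dominated convergence. It is also bounded by $\|h\|_\infty^n\,p$. Hence $k^{\varepsilon,h}\to k^{0,h}$ continuously.

Take $h=\Theta_\delta V_0$, so that $|h|\le CG$ uniformly in $\delta$. The inequality $|e^a-e^b|\le|a-b|e^{|a|+|b|}$, Cauchy–Schwarz, (4.3) and (4.4) give
$$|k_t^\varepsilon(x,y)-k_t^{\varepsilon,h}(x,y)|\le Ct^{-N}\|V_\varepsilon-\Theta_\delta V_0\|_{\varepsilon,T}.$$
Letting $\varepsilon\to0$ and then $\delta\to0$, we conclude by (3.8). ∎

Fix $\varepsilon>0$. The map $u\mapsto f=\Psi_\varepsilon u$ is unitary from $L^2(\mu_\varepsilon)$ to $L^2(dz)$. It carries the Dirichlet form to $\int\big(\frac12|\nabla f|^2+\frac{\Delta\Psi_\varepsilon}{2\Psi_\varepsilon}f^2\big)dz$ on $H^1$, and the potential here is bounded. The classical Feynman–Kac formula, continuity in $z$ and the Markov property therefore give, on paths up to time $t$,
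$$dP_z^\varepsilon=\frac{\Psi_\varepsilon(Z_t)}{\Psi_\varepsilon(z)}\exp\Big(-\int_0^t\frac{\Delta\Psi_\varepsilon}{2\Psi_\varepsilon}(Z_s)\,ds\Big)\,d\mathbb W_z.$$
Equivalently,
$$\frac{\mathbb W_z[e^{I^\varepsilon_t}F]}{\Psi_\varepsilon(z)}=\nu_z^\varepsilon(F),\qquad\text{where}\quad\nu^\varepsilon_z(F):=E_z^\varepsilon\Big[e^{\int_0^tV_\varepsilon(Z_s)ds}\frac F{\Psi_\varepsilon(Z_t)}\Big].\tag{4.5}$$
We define the finite measure $\nu^0_z$ by the same expression.

**Proposition 4.3.** *For $F$ as in Theorem 2(c), $\nu^\varepsilon_z(F)\to\nu_z^0(F)$ continuously in $z$.*

*Proof.* Let $0=t_0<\dots<t_n=t$ and $y_0=z$. Under $\nu_z^\varepsilon$, the distribution of $(Z_{t_1},\dots,Z_{t_n})$ is
$$\Psi_\varepsilon(y_n)^{-1}\prod_{j=1}^nk^\varepsilon_{t_j-t_{j-1}}(y_{j-1},y_j)\,\mu_\varepsilon(dy_j).$$
By Proposition 4.2 and dominated convergence, these distributions converge in total variation when $\varepsilon\to0$ and the starting points converge. This covers $F=f(Z_t)$.

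By (3.6), the laws $P^\varepsilon_z$ are tight for bounded $z$. By (3.7), the densities $d\nu_z^\varepsilon/dP^\varepsilon_z$ are bounded in $L^2(P_z^\varepsilon)$. So the measures $\nu_z^\varepsilon$ are tight, and they converge weakly on path space. ∎

## 5. The product diffusion and the formula

### Existence

Let $\mathcal L_\varepsilon=\frac12\Delta+\nabla\log\Psi_\varepsilon\cdot\nabla$ and $\varphi\in C_c^\infty$. For $\varepsilon>0$ and every $z$,
$$P_t^\varepsilon\varphi(z)-\varphi(z)=\int_0^tP_s^\varepsilon\mathcal L_\varepsilon\varphi(z)\,ds.$$
Replace the drift on the right by $\Theta_\delta\nabla\log\Psi_0$, with an error controlled by (3.8). Let $\varepsilon\to0$ using Lemma 4.1, and then let $\delta\to0$. The identity follows for $\varepsilon=0$ and every $z$.

By the Markov property, $\varphi(Z_t)-\int_0^t\mathcal L_0\varphi(Z_s)ds$ is a $P^0_z$-martingale. The drift is integrable along paths by (2.5) and (3.7). Localising and applying Lévy's theorem shows that
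$$W^0_t=Z_t-z-\int_0^t\nabla\log\Psi_0(Z_s)\,ds$$
is a Brownian motion under $P_z^0$.

Put
$$\chi=\log\frac\Pi{\Psi_0}=\sum_\sigma\log\frac{\kappa_\sigma}{\kappa_\sigma+\theta}(z_\sigma).$$
Each summand vanishes for $|z_\sigma|\le1$. So $\chi$ is smooth on $\mathbb R^{2N}$, and its gradient is bounded. On $D$ we have $U-V_0=\mathcal L_0\chi+\frac12|\nabla\chi|^2$. By Itô's formula, the stochastic exponential of $\int\nabla\chi(Z)\cdot dW^0$ is
$$M_t=\exp\Big(\chi(Z_t)-\chi(z)-\int_0^t(U-V_0)(Z_s)\,ds\Big).$$
It is a martingale and a multiplicative functional, and $E_z^0M_t^2\le e^{Ct}$.

Define $d\mathbf P_z=M_t\,dP_z^0$ on paths up to time $t$. These laws are strong Markov, and they solve (1.3) by Girsanov's theorem. Write $\mathbf P_t$ for their semigroup. Since $\sup_zE_z^0|M_s-1|\to0$ as $s\to0$, for bounded Borel $f$ the function $\mathbf P_tf$ is the uniform limit of the continuous functions $P^0_s\mathbf P_{t-s}f$. This is the strong Feller property.

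### Proof of Theorem 2(b) and (c)

Part (b) follows from $|U|\le CG$, (3.7), the bound on $E_z^0M_t^2$, and Cauchy–Schwarz.

The formula for $M_t$ gives
$$\mathbf E_z\Big[e^{\int_0^tU(Z_s)ds}\frac F{\Pi(Z_t)}\Big]=e^{-\chi(z)}\nu_z^0(F).$$
By (2.2), $\Psi_\varepsilon/\Pi_\varepsilon\to e^{-\chi}$ locally uniformly. Part (c) now follows from (4.5) and Proposition 4.3. ∎

### Proof of Theorem 3

By (4.5) and Proposition 4.3, for all $\varepsilon\in[0,\varepsilon_0]$,
$$Q^\varepsilon_t(x,y)=\Psi_\varepsilon(x)\,k_t^\varepsilon(x,y)\,\Psi_\varepsilon(y).$$
By (2.2) and (3.1), $\Psi_\varepsilon(x)\Psi_\varepsilon(y)\Gamma\asymp t^{-N}J_t^\varepsilon(x)J_t^\varepsilon(y)$. So (4.2) gives the kernel bounds.

Inequality (3.4) with $z=y$ and $R=\sqrt t$ gives $1\le J_t^\varepsilon(y)\le C\prod_\sigma\ell(|y_\sigma|/\sqrt t)$. By Hölder's inequality, the right side has bounded Gaussian averages at scale $\sqrt t$. Integrating the kernel bounds in $y$ yields $Q_t^\varepsilon1\asymp J^\varepsilon_t$.

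Finally, $Q_t(x,y)/(\Pi(x)\Pi(y))=e^{-\chi(x)-\chi(y)}k_t^0(x,y)$, which is continuous and positive by Proposition 4.2. ∎

### Proof of Corollary 4

Let $h(z)$ be the right side of (1.4) with $F=1$. It is continuous, finite and positive, and $h(0)=c_N(t)$. Since $\Pi_\varepsilon(0)\sim L^{\binom N2}$, the second limit is (1.4) at $z=0$.

By (1.5) and (1.6),
$$\mathbb E[\mathscr Z_t(\varphi_\delta)^N]=\int\varphi^{\otimes N}(y)\,h(\delta y)\prod_\sigma\kappa_\sigma(\delta y_\sigma)\,dy.$$
For $x\neq0$, the ratio $\kappa_\sigma(\delta x)/\log(1/\delta)$ tends to $1$. For $\delta\le1/2$ it is at most $C\ell(|x|)$. Dominated convergence gives the first limit. ∎

## 6. No multiple contacts and infinite lifetime

The next result covers both Chen's process and ours. Consider drifts of the form
$$a(z)=\sum_\sigma c_\sigma(z)\,\nabla_z\log\kappa_\sigma(z_\sigma),\qquad0\le c_\sigma\le1.$$
Equation (1.3) has $c_\sigma=1$. The many-$\delta$ motion has $c_\sigma=w_\sigma\kappa_\sigma(z_\sigma)/\Phi(z)$.

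**Proposition 6.1.** *Let $\zeta$ be the increasing limit of stopping times $\zeta_n<\zeta$. Let $Z$ solve $dZ=a(Z)dt+dW$ on $[0,\zeta)$, starting from $z\notin S$. For each $T<\infty$, the following hold almost surely.*

(i) *$\inf_{s<\zeta\wedge T}\operatorname{dist}(Z_s,S)>0$.*

(ii) *There are no times $t_m$ increasing strictly to $\zeta\wedge T$ and pairs $\sigma_m$ such that $(Z_{t_m})_{\sigma_m}=0$ and $\sigma_{m+1}\ne\sigma_m$ for all $m$.*

*Proof.* Let $\mathcal H$ be the finite family of intersections of one or more subspaces $\{z_\sigma=0\}$. The set $S$ is the union of those of codimension at least $4$.

Fix $H\in\mathcal H$ of codimension $n$. Let $\pi$ be the orthogonal projection onto $H^\perp$, and put $r(z)=|\pi z|$. Call $\sigma$ *internal* if $z_\sigma$ vanishes on $H$, and *external* otherwise. On $D$,
$$|\pi z\cdot a(z)|\le\sum_\sigma|(\pi z)_\sigma|\,|b_\sigma(z_\sigma)|,\qquad |(\pi z)_\sigma|\le\sqrt2\,r(z).$$
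For internal pairs, $(\pi z)_\sigma=z_\sigma$, and $|x||b_\sigma(x)|\to0$ as $x\to0$. Also, $b_\sigma$ is bounded on $|x|\ge\delta$ for each $\delta>0$. Hence for each $\delta\in(0,1)$ there is $r_0\in(0,\delta]$ such that
$$|\pi z\cdot a(z)|\le1\quad\text{if }r(z)\le r_0\text{ and }|z_\sigma|\ge\delta\text{ for all external }\sigma.\tag{6.1}$$

Let $\tau_\delta$ be the first time $s<\zeta$ at which $r(Z_s)+|(Z_s)_\sigma|\le2\delta$ for some external $\sigma$, with $\tau_\delta=\infty$ if there is none. Before $\tau_\delta$, (6.1) applies whenever $r(Z_s)\le r_0$. For $h\in C^2(0,\infty)$,
$$(\tfrac12\Delta+a\cdot\nabla)\,h(r)=\tfrac12h''(r)+\frac{h'(r)}r\Big(\frac{n-1}2+\pi z\cdot a(z)\Big).\tag{6.2}$$

For external $\sigma$, the subspace $H'=H\cap\{z_\sigma=0\}$ is strictly smaller than $H$, and $\operatorname{dist}(z,H')\le C(r(z)+|z_\sigma|)$. Therefore:

> $(*)$ If the path on $[0,\zeta\wedge T)$ stays at positive distance from every $H'\in\mathcal H$ with $H'\subsetneq H$, then $\tau_\delta\ge\zeta\wedge T$ for some rational $\delta\in(0,1)$.

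(i) We use induction on $\dim H$ among subspaces with $n\ge4$. Choose $h\ge0$ equal to $-\log r$ on $(0,r_0/2]$ and constant on $[r_0,\infty)$. Before $\tau_\delta$, on $r\le r_0/2$, expression (6.2) equals
$$-r^{-2}\Big(\frac{n-2}2+\pi z\cdot a\Big)\le0.$$
On $r\geq r_0/2$ it is bounded, by (6.1).

Let $\tau'$ be the first time that $r(Z)\le\rho$, where $\rho<\min(r_0/2,r(z))$. Apply Itô's formula up to $\zeta_k\wedge T\wedge\tau_\delta\wedge\tau'$ and let $k\to\infty$. This gives
$$\log(1/\rho)\;\mathbb P(\tau'<\zeta\wedge T\wedge\tau_\delta)\le h(r(z))+C_\delta T.$$
Let $\rho\to0$. Then $r(Z)$ is almost surely bounded away from zero before $\zeta\wedge T\wedge\tau_\delta$. The induction hypothesis and $(*)$ remove $\tau_\delta$. For the smallest $H$ there are no external pairs and $\tau_\delta=\infty$, which starts the induction.

(ii) Take $H=\{z_\sigma=0\}$. By (i) and $(*)$, it suffices to work on $\{\tau_\delta\ge\zeta\wedge T\}$ for a fixed $\delta$. Choose $h$ equal to $r^2$ near zero and to $1$ on $[r_0,\infty)$.

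By (6.1) and (6.2), the semimartingale $h(r(Z_s))$ has bounded drift and diffusion coefficients before $\tau_\delta$. It therefore converges as $s\uparrow\zeta\wedge T$. It equals $0$ when $\sigma$ is in contact. It equals $1$ when another pair is in contact, since then $r>2\delta$. So these two kinds of contact times cannot both accumulate at $\zeta\wedge T$. A sequence as in (ii) would make them both accumulate, for any pair $\sigma$ occurring in it infinitely often. ∎

**Proof of Theorem 1.** Apply Proposition 6.1 with $\zeta=T_\partial$ and $\zeta_n=T^n\wedge n$. On $\{T_\partial<T\}$, the times $t_m=T^m$ violate (ii). So this event is null for every $T$. ∎

## 7. Uniqueness: end of the proof of Theorem 2(a)

**Step 1: one interacting pair.** Fix $\sigma$ and drop it from $\kappa$, $b$ and $\beta$. Consider
$$dY=\nabla_z\log\kappa(Y_\sigma)\,dt+dW.\tag{7.1}$$
A measurable family of solutions from all points exists, by §5 for $N=2$ together with independent Brownian motions for the other particles.

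Let $Y$ be any solution. Then $X=Y_\sigma$ solves $dX=2b(X)dt+\sqrt2\,dB$ for a planar Brownian motion $B$. Off the origin, its generator is
$$\mathcal A=\Delta+2b\cdot\nabla=\kappa^{-1}(\Delta-\beta)\kappa.$$
The orthogonal projection $Y'$ of $Y$ onto $H=\{z_\sigma=0\}$ is a Brownian motion in $H$ having zero covariation with $X$.

Take $\alpha>0$, $\xi\in H$ and $f\in C_c^\infty(\mathbb R^2\setminus\{0\})$. Put
$$m=(\beta+\alpha+|\xi|^2/2)^{1/2},\qquad h=(m^2-\Delta)^{-1}(\kappa f),$$
$$c_*=\frac{h(0)}{\log(m/\sqrt\beta)},\qquad u=\frac{h+c_*K_0(m|\cdot|)}\kappa,\qquad u(0)=c_*.$$
Then $(\alpha+|\xi|^2/2-\mathcal A)u=f$ off the origin. Since $m>\sqrt\beta$, both $u$ and $\nabla u$ are bounded at infinity. The function $\kappa(u-c_*)=h+c_*(K_0(m|\cdot|)-\kappa)$ is $C^1$ and vanishes at the origin. Hence, near the origin,
$$|u(x)-c_*|\le C|x|/\ell(|x|),\qquad|\nabla u(x)|\le C/\ell(|x|).$$

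The functions $u_\delta=c_*+(u-c_*)\theta(\cdot/\delta)$ are smooth, with uniformly bounded gradients. For small $\delta$,
$$|\mathcal Au_\delta-\theta(\cdot/\delta)\mathcal Au|\le Cg(\delta)\mathbf 1_{\{\delta\le|x|\le2\delta\}}\le C|b|\mathbf 1_{\{0<|x|\le2\delta\}}.$$
Since $\int_0^t|b(X_s)|ds<\infty$, we can let $\delta\to0$ in Itô's formula for $u_\delta(X)$. So Itô's formula holds for $u(X)$, and
$$e^{-\alpha t+i\xi\cdot Y'_t}u(X_t)+\int_0^te^{-\alpha s+i\xi\cdot Y_s'}f(X_s)\,ds$$
is a bounded martingale.

Thus the starting point determines the Laplace transform of the continuous function $s\mapsto\mathbb E[e^{i\xi\cdot Y_s'}f(X_s)]$. This determines the law of $Y_s$ off $H$. As the law of $Y_s'$ is known, it determines the whole law of $Y_s$. Uniqueness of one-time marginals from every starting point implies uniqueness in law, by the conditioning argument of [SV, §6.2].

So (7.1) is well posed. By Girsanov's theorem, it remains well posed after adding a bounded Borel drift.

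**Step 2: $z\notin S$.** Every point outside $S$ has a neighbourhood on which the drift of (1.3) equals that of (7.1), for some $\sigma$, plus a bounded field. A solution stopped on leaving this neighbourhood can be continued as a solution of the corresponding well-posed equation. Its stopped law is therefore unique.

By Proposition 6.1(i), any solution from $z\notin S$ stays in a compact subset of $\mathbb R^{2N}\setminus S$ on each bounded time interval. Iterating at successive exit times, as in the localisation argument of [SV, §6.6], shows that its law is $\mathbf P_z$.

**Step 3: $z\in S$.** Let $Y$ be any solution from $z$. It spends zero time outside $D$. So there are deterministic times $s_n\downarrow0$ with $Y_{s_n}\in D$ almost surely.

Condition on the past at time $s_n$. Proposition 6.1(i) shows that $Y$ avoids $S$ after $s_n$, and hence at all positive times. Step 2 gives, for bounded continuous $f$ and $t>0$,
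$$\mathbb Ef(Y_{t+s_n})=\mathbb E\,\mathbf P_tf(Y_{s_n}).$$
By the strong Feller property, letting $n\to\infty$ yields $\mathbb Ef(Y_t)=\mathbf P_tf(z)$. One-time marginals are now unique from every starting point, so uniqueness in law follows. This completes the proof of Theorem 2. ∎

## References

- [AHS] S. Albeverio, R. Høegh-Krohn, L. Streit, Energy forms, Hamiltonians, and distorted Brownian paths, *J. Math. Phys.* 18 (1977).
- [AvR] S. Andres, M.-K. von Renesse, Uniqueness and regularity for a system of interacting Bessel processes via the Muckenhoupt condition, *Trans. Amer. Math. Soc.* 364 (2012).
- [C1] Y.-T. Chen, Delta-Bose gas from the viewpoint of the two-dimensional stochastic heat equation, *Ann. Probab.* 52 (2024), 127–187.
- [C2] Y.-T. Chen, Two-dimensional delta-Bose gas: skew-product relative motions, arXiv:2207.06331.
- [C3] Y.-T. Chen, Stochastic motions of the two-dimensional many-body delta-Bose gas, II: Many-$\delta$ motions, arXiv:2505.01704.
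- [C4] Y.-T. Chen, Stochastic motions of the two-dimensional many-body delta-Bose gas, III: Path integrals, arXiv:2505.03006.
- [CM] J. Clark, B. Mian, On planar Brownian motion singularly tilted through a point potential, *Electron. J. Probab.* (2025).
- [CSZ] F. Caravenna, R. Sun, N. Zygouras, The critical 2d stochastic heat flow, *Invent. Math.* 233 (2023).
- [DFT] G. Dell'Antonio, R. Figari, A. Teta, Hamiltonians for systems of $N$ particles interacting through point interactions, *Ann. Inst. H. Poincaré Phys. Théor.* 60 (1994), 253–290.
- [FKS] E. Fabes, C. Kenig, R. Serapioni, The local regularity of solutions of degenerate elliptic equations, *Comm. PDE* 7 (1982).
- [FPY] P. Fitzsimmons, J. Pitman, M. Yor, Markovian bridges: construction, Palm interpretation, and splicing, *Seminar on Stochastic Processes 1992*, Birkhäuser, 1993.
- [FS] R. L. Frank, R. Seiringer, Large particle number asymptotics for point-interacting bosons in the plane, arXiv:2611.06669.
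- [GH] M. Griesemer, M. Hofacker, From short-range to contact interactions in two-dimensional many-body quantum systems, *Ann. Henri Poincaré* 23 (2022), 2769–2818.
- [GQT] Y. Gu, J. Quastel, L.-C. Tsai, Moments of the 2D SHE at criticality, *Probab. Math. Phys.* 2 (2021).
- [J] R. Jastrow, Many-body problem with strong forces, *Phys. Rev.* 98 (1955).
- [K] T. Kilpeläinen, Weighted Sobolev spaces and capacity, *Ann. Acad. Sci. Fenn. Math.* 19 (1994).
- [LW] X.-M. Li, T.-C. Wang, Near-optimal bounds for the critical 2d SHF and the delta-Bose gas, arXiv:2611.03191.
- [LZ] Z. Liu, N. Zygouras, On the moments of the mass of shrinking balls under the critical 2d stochastic heat flow, *Comm. Math. Phys.* 407 (2026), 132.
- [St] K.-T. Sturm, Analysis on local Dirichlet spaces I, *J. Reine Angew. Math.* 456 (1994); II, *Osaka J. Math.* 32 (1995); III, *J. Math. Pures Appl.* 75 (1996).
- [SV] D. W. Stroock, S. R. S. Varadhan, *Multidimensional Diffusion Processes*, Springer, 1979.
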